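\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\lk{\operatorname{lk}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\rk{\operatorname{rk}}
\def\gr{\operatorname{gr}}
\def\kk{\Bbbk}
\def\D{\mathfrak D}
\def\g{\mathfrak g}
\def\PP{\mathcal P}
\def\JJ{\mathcal J}
\def\TT{\mathcal T}

\begin{document}

\title[The $\gamma$-monotonicity of flag subdivisions]{The $\gamma$-monotonicity of flag subdivisions\\ via squares in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\gamma$-vector of a flag sphere can only increase under flag subdivision, as conjectured by Postnikov, Reiner and Williams. We also prove Athanasiadis' conjecture on the local $\gamma$-vector of a flag subdivision of a simplex for the entries $\xi_k$ with $k\le3$ in every dimension, and in full for simplices with at most eight vertices. The main tools are generic modules over a Koszul dual algebra and the tensor square of a cycle in characteristic two.
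\end{abstract}
\maketitle

\section{Introduction}

If $h(t)=t^dh(1/t)$, the \emph{$\gamma$-coefficients} of the polynomial $h$ are defined by $h(t)=\sum_k\gamma_kt^k(1+t)^{d-2k}$, and $h$ is \emph{$\gamma$-positive} when none of them is negative. The two model examples are the Eulerian polynomial $A_n(t)$ and the derangement polynomial $d_n(t)$, which count permutations and derangements of $[n]$ by excedances. Let $\D_{n,k}$ be the set of permutations of $[n]$ with $k$ descents, no two of them adjacent and none in the first position. Let $\widetilde\D_{n,k}$ consist of the members of $\D_{n,k-1}$ that end with an ascent.

\begin{theorem}[Foata--Sch\"utzenberger \cite{fs}, Lin--Zeng \cite{lz}]\label{classical}
For $n\ge2$,
\[
A_n(t)=\sum_k|\D_{n,k}|\,t^k(1+t)^{n-1-2k},\qquad
d_n(t)=\sum_k|\widetilde\D_{n,k}|\,t^k(1+t)^{n-2k}.
\]
\end{theorem}

Lin and Zeng obtained $q$-analogues of both expansions from a group action. Here we study the geometric conjectures that are meant to explain such expansions when no group action is available.

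A simplicial complex is \emph{flag} if every clique of its graph is a face. Homology is taken over $\mathbb F_2$. A \emph{sphere} is a homology sphere: the link of every face, including the empty one, has the homology of a sphere of its dimension. All triangulations of topological spheres qualify. If $\Delta$ has dimension $d-1$, put $h(\Delta,t)=\sum_{G\in\Delta}t^{|G|}(1-t)^{d-|G|}$. For a sphere this polynomial is symmetric, with $\gamma$-coefficients $\gamma_k(\Delta)$; we set $\gamma_k(\Delta)=0$ for $2k>d$.

A \emph{subdivision} of $\Delta$ is a vertex-induced homology subdivision in the sense of \cite{ath}. This is a complex $\Delta'$ with a carrier map $\sigma:\Delta'\to\Delta$ such that each $\Delta'_G=\sigma^{-1}(2^G)$ is an induced subcomplex and a homology ball of dimension $\dim G$ with interior $\sigma^{-1}(G)$. Every geometric subdivision is of this kind. For a subdivision $\Gamma$ of the simplex on $[d]$, Stanley's \emph{local $h$-polynomial} \cite{st} and its $\gamma$-coefficients are given by
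\begin{equation}\label{localh}
\ell(\Gamma,t)=\sum_{S\subseteq[d]}(-1)^{d-|S|}h(\Gamma_S,t)=\sum_k\xi_k(\Gamma)\,t^k(1+t)^{d-2k}.
\end{equation}
The barycentric subdivision of the simplex on $[n]$ has local $h$-polynomial $d_n(t)$, and its boundary has $h$-polynomial $A_n(t)$.

Gal \cite{gal} conjectured that $\gamma_k(\Delta)\ge0$ for all flag spheres. Postnikov, Reiner and Williams \cite[Conjecture~14.2]{prw} conjectured that $\gamma_k$ is monotone under flag geometric subdivisions. Athanasiadis \cite[Conjectures~1.4 and~5.4]{ath} extended this to the subdivisions above, and conjectured further that $\xi_k(\Gamma)\ge0$ whenever $\Gamma$ is flag. Building on a theorem of Davis and Okun \cite{do}, he proved the first cases.

\begin{theorem}[Athanasiadis \cite{ath}]
Monotonicity holds for flag spheres of dimension $3$ and $4$, and $\xi_k(\Gamma)\ge0$ for flag subdivisions of the simplex with four vertices.
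\end{theorem}

The local conjecture is also known for barycentric subdivisions of regular cell decompositions of the simplex \cite{kms}. Our first result settles monotonicity in all dimensions.

\begin{theorem}\label{mono}
If $\Delta'$ is a flag subdivision of a flag sphere $\Delta$, then $\gamma_k(\Delta')\ge\gamma_k(\Delta)$ for all $k$.
\end{theorem}

\begin{theorem}\label{local}
Let $\Gamma$ be a flag subdivision of the simplex on $[d]$. Then $\xi_k(\Gamma)\ge0$ if $k\le3$ or $2k=d$. In particular, $\ell(\Gamma,t)$ is $\gamma$-positive for $d\le8$.
\end{theorem}

For $k=2$, Theorem~\ref{local} says that $\Gamma$ has at least $(2d-3)a+b$ interior edges, where $a$ counts the interior vertices and $b$ the vertices interior to a facet of the simplex. For the barycentric subdivision with $d=4$ we get $\xi_2=14-5-4=5=|\widetilde\D_{4,2}|$. We do not prove the local conjecture for $4\le k<d/2$.

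Both theorems follow from one inequality. For a face $F$ of a sphere $\Delta$ put
\[
\xi_k(\Delta,F)=\sum_{S\subseteq F}(-1)^{|S|}\gamma_k(\lk S).
\]

\begin{theorem}\label{main}
Let $F$ be a face of a flag sphere $\Delta$. Then $\xi_k(\Delta,F)\ge0$ in each of the following cases:
\begin{itemize}
\item[(a)] every vertex outside $F$ has at most two non-neighbours in $F$;
\item[(b)] $F$ is a facet and $k\le3$.
\end{itemize}
\end{theorem}

For $|F|=0$ and $|F|=1$, part (a) is the inequality conjectured by Gal and the link inequality conjectured by Chudnovsky and Nevo \cite{cn}, respectively. Our proof covers these cases along the way and does not assume them. For an edge $uv$, part (a) reads
\[
\gamma_k(\Delta)+\gamma_k(\lk uv)\ge\gamma_k(\lk u)+\gamma_k(\lk v).
\]

We realize $\xi_k(\Delta,F)$ as an Euler characteristic and show that the cohomology lies in a single degree. This is the strategy of Davis and Okun \cite{do}. Generic finite-dimensional modules take the place of their $\ell^2$-coefficients, and the integrality of ranks is modelled on the Atiyah conjecture \cite{lin}. Our complex is a twisted form of the resolution of local face modules by Larson, Payne and Stapledon \cite{lps}. Squaring in characteristic two entered face enumeration with the anisotropy method \cite{pp,app}, which Larson and Stapledon applied to local $h$-vectors \cite{ls}. The homological form of squaring that we need is the classical construction of Smith and Steenrod; see \cite{vdb} for a recent use in commutative algebra.

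Section~\ref{sec:deduce} derives Theorems~\ref{mono} and~\ref{local} from Theorem~\ref{main}. Sections~\ref{sec:complex} and~\ref{sec:generic} construct the complex and its coefficients, and Section~\ref{sec:squares} studies squares of cycles. Theorem~\ref{main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:end} gives two further consequences.

\section{Proof of Theorems~\ref{mono} and~\ref{local}}\label{sec:deduce}

A subdivision $\Delta'$ of a sphere $\Delta$ is a sphere. Indeed, the link of $G\in\Delta'$ is the union of its links in the $\Delta'_H$ with $H\supseteq\sigma(G)$. For $H=\sigma(G)$ this link is a sphere, and for all other $H$ it is acyclic. So the union has the homology of the join of that sphere with $\lk_\Delta\sigma(G)$.

\begin{proof}[Proof of Theorem~\ref{mono}]
Fix a vertex $v$ of $\Delta$. Let $E$, $B$ and $B'$ be the preimages under $\sigma$ of the link of $v$, its closed star and its deletion. These three subcomplexes of $\Delta$ are induced, and the carrier of a face is the union of the carriers of its vertices. Hence $E$, $B$ and $B'$ are induced in $\Delta'$. With a new vertex $v^+$, put
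\[
\Delta^+=B\cup(v^+*E),\qquad \Delta''=B'\cup(v*E).
\]
Both complexes are flag. The first subdivides the suspension of $\lk_\Delta v$ and the second subdivides $\Delta$, so both are spheres. Counting faces gives $h(\Delta')+(1+t)h(E)=h(\Delta^+)+h(\Delta'')$. Therefore
\begin{equation}\label{step}
\gamma_k(\Delta')-\gamma_k(\Delta'')=\xi_k(\Delta^+,\{v^+\})\ge0
\end{equation}
by Theorem~\ref{main}(a). Passing from $\Delta'$ to $\Delta''$ removes every vertex whose carrier properly contains $\{v\}$, and creates no vertex with a carrier of size at least two. After doing this for each vertex of $\Delta$ in turn, we are left with $\Delta$ itself.
\end{proof}

We now fix notation for the rest of the paper. Let $\Delta$ be a flag sphere of dimension $d-1$, and identify the face $F$ with a subset of $[d]$. Let $V$ be the set of vertices outside $F$, and $\Gamma$ the subcomplex induced on $V$. For $j\in F$ let $V_j\subseteq V$ be the set of non-neighbours of $j$. For $T\subseteq F$ put $V_T=\bigcup_{j\in T}V_j$, and let $\Gamma^T$ be induced on $V\setminus V_T$. Thus $\Gamma^T$ plays the role of $\Gamma$ for the pair $(\lk T,F\setminus T)$. Put
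\[
\ell(t)=\sum_{S\subseteq F}(-1-t)^{|S|}h(\lk S,t)=\sum_k\xi_k(\Delta,F)\,t^k(1+t)^{d-2k}.
\]
Write the $h$-polynomials as Hilbert series of face rings. Since $\Delta$ is flag and $\frac1{1-t}-\frac{1+t}{1-t}=\frac{-t}{1-t}=1-\frac1{1-t}$, we obtain
\begin{equation}\label{ell}
\ell(t)=(1-t)^d\sum_{\alpha}t^{|\alpha|}\Bigl(\frac{-t}{1-t}\Bigr)^{m(\alpha)}=\sum_{T\subseteq F}(-1)^{|T|}h(\Gamma^T,t).
\end{equation}
Here $\alpha\in\mathbb N^V$ has support in $\Gamma$, and $m(\alpha)$ counts the $j\in F$ such that $V_j$ misses this support.

\begin{proof}[Proof of Theorem~\ref{local}]
Given a flag subdivision $\Gamma$ of the simplex, take a new copy $F$ of $[d]$ and put $\Delta=\bigcup_{T\subseteq F}2^T*\Gamma_{[d]\setminus T}$, as in \cite{ath}. This is a flag subdivision of the boundary of the cross-polytope, and $\Gamma^T=\Gamma_{[d]\setminus T}$. By \eqref{localh} and \eqref{ell} we have $\xi_k(\Gamma)=\xi_k(\Delta,F)$, so Theorem~\ref{main}(b) applies for $k\le3$. If $2k=d$, then $\xi_k(\Delta,F)=\xi_k(\Delta,\emptyset)$ and part (a) applies.
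\end{proof}

\section{A complex for the $\gamma$-coefficients}\label{sec:complex}

Fix $k$ with $c=d-2k\ge0$, and let $\kk$ be the algebraic closure of $\mathbb F_2$. Let $R=\kk[\Gamma]$ be the face ring and $J_j=(x_v:v\in V_j)$. For $S\subseteq\{0,\dots,d\}$ put $I^S=\bigcap_{j\in S\cap F}J_j$.

\begin{lemma}\label{cm}
Each $\kk[\Gamma^T]$ is Cohen--Macaulay of dimension $d-|T|$. Each $I^S$ has depth $d$, and $I^F$ is the canonical module of $R$.
\end{lemma}

\begin{proof}
The link of $G$ in $\Gamma$ arises from the sphere $\lk_\Delta G$ by deleting the vertices of one face. So it is that sphere or, by Alexander duality, acyclic. Reisner's criterion gives the first claim for $\Gamma$, and hence for every $\Gamma^T$. For $j\in F\setminus S$, the quotient $I^S/I^{S\cup j}$ is the corresponding ideal of $\kk[\Gamma^{\{j\}}]$. The second claim follows by induction on $|S|$. Finally, $\kk[\Delta]$ is Gorenstein, so the canonical module of $R$ is the annihilator of $(x_j:j\in F)$ in $\kk[\Delta]$. This annihilator is $I^F$.
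\end{proof}

The sets $V_j$ may overlap, and we separate them by adding variables. Let $\widetilde R$ have the variables $x_v$ for $v\in V$ and $x_{vj}$ for $j\in F$, $v\in V_j$. Both $x_v$ and $x_{vj}$ have multidegree $v$. A monomial is zero unless its multidegree has support in $\Gamma$. Let $\widetilde I^S$ be spanned by the monomials that contain some $x_{vj}$ for each $j\in S\cap F$. We map $\widetilde R$ onto $R$ by $x_{vj}\mapsto x_v$.

Take commuting \emph{letters} $y_0,\dots,y_c$ and $e_0,\dots,e_d$ with $e_j^2=0$. The \emph{degree} of a monomial is its number of $x$-factors. Its \emph{excess} is its number of letters minus its number of variables. Let $C$ be the graded algebra formed by the elements of excess $0$ in $\bigoplus_S\widetilde I^S[y]\,e_S$.

For $W\subseteq V$, $E\subseteq F$ and $r\ge0$, take instead the elements of excess $r$, and set to zero the variables with multidegree outside $W$ and the letters $e_j$ with $j\in E$. Call the resulting $C$-module $C(W,E,r)$.

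\begin{lemma}\label{koszul}
The algebra $C$ is Koszul. Each $C(W,E,r)$ is generated in degree $0$ and has a linear resolution.
\end{lemma}

\begin{proof}
Call a letter \emph{common} unless it is $e_j$ with $j\in F$. Number the variables $1,\dots,n$ and the common letters $1,2,\dots$, and write $\nu$ for these numbers. The algebra is generated by the $xb$ with $b$ common and by the $x_{vj}e_j$. The module is generated by the products $b_1\cdots b_r$ of common letters, which we regard as attached to a variable numbered $n+1$. Give these generators the costs $-\nu(x)\nu(b)$, $N\nu(x_{vj})$ and $-(n+1)\sum\nu(b_i)$, with $N$ large.

Consider a factorization of a nonzero monomial. Suppose that some $e_j$ with $j\in F$ is not attached to the first $x_{vj}$ present, or that two common letters are ordered oppositely to their variables. Then an exchange between two factors lowers the cost. Exactly one factorization admits no exchange, so it is the unique cheapest one.

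As $\Gamma$ is flag, a product is nonzero and admits no exchange if and only if this holds for every two of its factors. So, for the filtration by cost, $\gr C$ is defined by quadratic monomials. Likewise $\gr C(W,E,r)$ is a direct sum of quotients of $\gr C$ by ideals generated by variables. Such quotients, including $\kk$, have linear resolutions \cite{hhr}. Graded Betti numbers are bounded by those of the associated graded objects, which proves the lemma.
\end{proof}

Let $U$ be the quadratic dual of $C$; see \cite{popo}. A $U$-module is a vector space $M$ with an element
\[
D=\sum_{j=0}^d\theta_je_j+\sum_{i=0}^c\eta_iy_i\in C_1\otimes\End M,\qquad D^2=0.
\]
In particular the $\theta_j,\eta_i\in\widetilde R_1\otimes\End M$ commute. Since we are in characteristic two, $D\otimes1+1\otimes D$ makes the tensor product of two modules a module. A module is \emph{nilpotent} if it has a finite filtration whose factors are the trivial module $\kk$. Put
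\[
Q(M)=\bigoplus_{S\subseteq\{0,\dots,d\}}I^S[y]\,e_S\otimes M,
\]
with differential $D$. Let $Q_k(M)$ be its part of excess $k$, graded by degree.

Call a nonzero finite-dimensional $M$ \emph{regular} if, for every $G\in\Gamma$, we have $\sum_{j=1}^d\theta_jM=\kk[x_v:v\in G]_1\otimes M$ after restriction from $R$ to $\kk[x_v:v\in G]$. Only the $\theta_j$ with $j$ in
\[
A(G)=\{j\in[d]: j\notin F\text{ or }V_j\cap G\ne\emptyset\}
\]
contribute to this sum. Since $G\cup([d]\setminus A(G))$ is a face of $\Delta$, we have $|G|\le|A(G)|$. By Hall's marriage theorem, the one-dimensional module with $\eta_i=0$ and general $\theta_j$ is regular.

Commuting endomorphisms of a finite-dimensional space whose images span it have an exact Koszul complex. This gives the following observation.
\begin{itemize}
\item[$(*)$] If $M$ is regular, the Koszul complex of $(\theta_j)_{j\in A(G)}$ is contractible after localization at any closed point of $\operatorname{Spec}R$ with support $G\ne\emptyset$. This holds over $R$ and over $\widetilde R$.
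\end{itemize}

For a subcomplex $\Sigma\subseteq\Gamma^T$ put $L(T,\Sigma)=\bigoplus_{S\subseteq[d]\setminus T}I^S\kk[\Sigma]\,e_S\otimes M$, with differential $\sum_{j\in[d]\setminus T}\theta_je_j$.

We shall twice use a standard regularity bound. Let a bounded free complex over a polynomial ring have generators of internal degree at most $r+h$ in homological degree $h$. If its homology has finite length, then $H_h$ vanishes in internal degrees above $r+h$. To see this, replace each term by its top local cohomology, which only shifts the homology.

\begin{lemma}\label{euler}
Let $M$ be regular.
\begin{itemize}
\item[(i)] $H^p(Q_k(M))=0$ unless $d-k\le p\le d$, and
\[
\sum_p(-1)^{p-d+k}\dim H^p(Q_k(M))=\xi_k(\Delta,F)\dim M.
\]
\item[(ii)] If $T\ne F$, then $L(T,\Sigma)$ has no cohomology in degrees $\ge d-|T|$.
\end{itemize}
\end{lemma}

\begin{proof}
Locally at a closed point with support $G\neq\emptyset$, filter $L(\emptyset,\Gamma)$ by the letters outside $A(G)$. The factors are tensor products of the Koszul complex in $(*)$ with modules. So the cohomology has finite length. By Lemma~\ref{cm} and the acyclicity lemma, it is concentrated at $S=[d]$. By \eqref{ell} its Hilbert series is $\ell(t)\dim M$.

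(i) Filter $Q_k(M)$ by the number of letters $e_0,y_0,\dots,y_c$. Write $\ell(t)=\sum\ell_it^i$. In degree $d-k+i$ the first page has dimension $\ell_{k-i}\,[t^i]\frac{1+t}{(1-t)^{c+1}}\dim M$, by the symmetry of $\ell$. This gives the vanishing, and the alternating sum is $\dim M$ times
\[
[t^k]\frac{(1-t)\ell(t)}{(1+t)^{c+1}}=\sum_{r=0}^k\xi_{k-r}(\Delta,F)\,[t^r](1-t)(1+t)^{2r-1}=\xi_k(\Delta,F).
\]

(ii) Apply the first paragraph to $(\lk T,F\setminus T)$. Its polynomial $\ell$ has constant term $0$, hence degree less than $d-|T|$. This proves the claim for $\Sigma=\Gamma^T$. The kernel of $L(T,\Gamma^T)\to L(T,\Sigma)$ is filtered by supports $G$. The factor for $G$ is the Koszul complex of $(\theta_j)_{j\in A(G)}$ on $x^G\kk[x_v:v\in G]\otimes M$. By $(*)$ and the regularity bound, its cohomology lies in degree $|G|\le d-|T|$. The long exact sequence finishes the proof.
\end{proof}

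\section{Generic modules}\label{sec:generic}

The algebras $C$ and $U$ are graded by multidegree. By \emph{parity} we mean multidegree modulo $2$, an element of $(\mathbb Z/2)^V$.

\begin{proposition}\label{generic}
There is a regular module $M$, graded by parity, such that $M\otimes M$ is nilpotent and
\[
H^p(Q_k(M))\longrightarrow H^p(Q_k(M\otimes N))
\]
is injective for all $p\le d$ and every nilpotent module $N\supseteq\kk$.
\end{proposition}

\begin{proof}
Let $u_1,\dots,u_m$ be the basis of $\g_1=U_1$ dual to the monomials. Let $\g_2\subseteq U_2$ be spanned by the squares $s_a=u_a^2$ and the brackets $[u_a,u_b]$, and put $\g_{n+1}=[\g_1,\g_n]$ for $n\ge2$. Then $\g=\bigoplus\g_n$ is a Lie algebra, and its elements act on tensor products by the Leibniz rule. Fix a multihomogeneous basis $\mathcal B$ of $\g_{\ge2}$.

For $n\ge2$, the elements $u_a\cdot u_a+s_a$ are central in the enveloping algebra of $\g/\g_{>n}$. Let $\bar U$ be the quotient by them. The relations of $U$ are symmetric tensors, because $C$ is commutative. So $\bar U$ is the quotient of $U$ by the ideal generated by $\g_{>n}$. By the Poincar\'e--Birkhoff--Witt theorem, $\bar U$ is a free right module of rank $2^m$ over the enveloping algebra $H$ of $\g_{\ge2}/\g_{>n}$, and $H$ is a domain.

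Let $q\ge n$ be a power of $2$. The elements $b^q$, for $b\in\mathcal B$ of degree at most $n$, generate a central polynomial ring $O$, over which $H$ is free of finite rank. Put $M_\chi=\bar U/(b^q-\chi_b)$ for scalars $\chi_b$. These modules are graded by parity, and $M_0$ is nilpotent.

Let $N$ be a finite-dimensional $\bar U$-module on which each $b^q$ is a scalar $\psi_b$. The module $\bar U\otimes N$ is free on $1\otimes N$, since $u\cdot(1\otimes w)$ is $u\otimes w$ plus terms whose first factor has lower degree. It follows that
\begin{equation}\label{untwist}
M_\chi\otimes N\cong M_{\chi+\psi}^{\oplus\dim N}.
\end{equation}
In particular $M_\chi\otimes M_\chi$ is nilpotent.

For a matrix $\rho$ over $U$, put $r(N)=\rk(\rho_N)/\dim N$. The algebra $H\otimes_O\operatorname{Frac}O$ is a finite-dimensional domain, hence a division algebra, and left multiplication by $\rho$ is right linear over it. So the generic value $r_{n,q}$ of $r(M_\chi)$ lies in $2^{-m}\mathbb Z$. Rank is superadditive in exact sequences, so \eqref{untwist} gives
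\[
r(N)\le r(M_0\otimes N)=r(M_\psi)\le r_{n,q}.
\]
Thus $r_{n,q}$ is weakly increasing in $n$ and $q$, and being bounded, it is eventually constant. Given finitely many matrices, we can therefore choose $M=M_\chi$ that maximizes $r$ for each of them among all modules $N$ as above, for all $n$ and $q$. This class contains the one-dimensional modules and the products of $M$ with nilpotent modules.

Apply this to the matrices that define regularity and to the differentials of $Q_k$ into degrees $p\le d$. Then $M$ is regular, because a one-dimensional module is. For each of these differentials and each nilpotent $N$, maximality and superadditivity give $r(M\otimes N)=r(M)$. So if $N\supseteq\kk$, the rank on $M\otimes N$ is the sum of the ranks on $M$ and on $M\otimes(N/\kk)$. This means that a boundary of $Q_k(M\otimes N)$ lying in $Q_k(M)$ is already a boundary there.
\end{proof}

\section{Squares of cycles}\label{sec:squares}

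Let $X$ be a vector space graded by a \emph{weight}, with an involution $\tau$ of weight $0$. Let $D'$, $D''=\tau D'\tau$ and $\delta=\tau\delta\tau$ be commuting square-zero operators of weights $1$, $1$ and $2$. Put
\[
\mathsf d=D'+D''+\delta,\qquad\partial=\mathsf d+1+\tau,\qquad
\overline X=\ker(1+\tau)/\operatorname{im}(1+\tau).
\]
Then $\mathsf d^2=\partial^2=0$, and $\bar{\mathsf d}=D'D''+\delta$ is a differential on $\overline X$. We assume that $X$ is also graded by a \emph{degree}, which $\tau$ preserves and $\mathsf d$ raises by $1$. All elements are finite sums.

\begin{lemma}\label{tate}
\begin{itemize}
\item[(i)] The top-degree component of a $\partial$-cycle is a $\mathsf d$-cycle. If it is a $\mathsf d$-boundary, then adding a $\partial$-boundary lowers the top degree.
\item[(ii)] Let $r=\sum_{i\ge w}r_i$ be a decomposition by weight, and let $\partial r$ have weights $\ge w+2$. Then $[(\partial r)_{w+2}]=\bar{\mathsf d}[r_w]$ in $\overline X$. If $[r_w]$ is a $\bar{\mathsf d}$-boundary, then adding a $\partial$-boundary to $r$ leaves only weights $>w$.
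\end{itemize}
\end{lemma}

\begin{proof}
For (i), if the top component is $\mathsf db$, add $\partial b$. In (ii), the equations in weights $w$ and $w+1$ say that $r_w$ and $s=r_{w+1}+D'r_w$ are fixed by $\tau$. Then
\[
(\partial r)_{w+2}=(1+\tau)(r_{w+2}+D's)+(D'D''+\delta)r_w.
\]
If $r_w=(D'D''+\delta)b+(1+\tau)b'$ with $\tau b=b$, then $\partial(b+D'b+b')$ is $r_w$ plus terms of higher weight.
\end{proof}

Take two copies $e'_j,e''_j$ of the letters $e_j$. Let $X(M)$ be the part of excess $d+1$ in
\[
\bigoplus_{S,S'}I^{S\cap S'}[y]\,e'_Se''_{S'}\otimes M\otimes M.
\]
Here $D'$ acts through the letters $e'_j$ and the first factor $M$, and $D''$ through the letters $e''_j$ and the second factor. The involution $\tau$ exchanges the two copies. We take $\delta=0$, and the weight is the degree.

Put $Y=y_0\cdots y_c$. If $\lambda\in Q_k(M)$ is a cycle of degree $p$, then $Y\lambda\otimes\lambda$, with the product taken over $R[y]$, has excess $2k+c+1=d+1$. It is a $\partial$-cycle of degree $2p$ in $X(M)$.

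\begin{proposition}\label{detect}
Let $M$ be finite-dimensional, and let $\lambda$ represent a nonzero class in $H^p(Q_k(M))$ with $p>d-k$. Then $Y\lambda\otimes\lambda$ is not $\partial$-homologous to an element of degree $0$.
\end{proposition}

\begin{proof}
The ring $P=R[y]$ has dimension $\nu=d+c+1<2p$ and canonical module $\Omega=I^FP$. Let $\mathbf f$ consist of the $N$th powers of the $y_i$ and of a linear system of parameters of $R$. For large $N$, the element $\lambda$ is nonzero in $Q/(DQ+\mathbf fQ)$, where $Q=Q(M)$. As $\Omega/\mathbf f\Omega$ is the injective hull of $\kk$ over $P/(\mathbf f)$, there is a homogeneous $P$-linear map $Q\to\Omega/\mathbf f\Omega$ that kills $DQ$ but not $\lambda$.

Let $K$ be the Koszul complex on $\mathbf f$. By Lemma~\ref{cm} and \cite[Proposition~3.3.3]{bh}, the module $\Hom(Q,\Omega)$ is maximal Cohen--Macaulay, and its reduction modulo $\mathbf f$ is $\Hom(Q,\Omega/\mathbf f\Omega)$. So $\Hom(Q,\Omega)\otimes K$ is a finite resolution of the latter, and our map lifts step by step to a chain map $a:Q\to\Omega\otimes K$. Define degree on $K$ as internal $x$-degree minus homological degree. We may take $a$ homogeneous, say of degree $s$. The component $g\in\Omega$ of $a(\lambda)$ in homological degree $0$ is not in $\mathbf f\Omega$.

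Since $\End\Omega=P$ and $\Omega\subseteq I^SP$ contains a nonzerodivisor, every map $I^SP\to\Omega$ is multiplication by some $b\in P$. So $a$ extends to a chain map from the ambient free module to $K$. Moreover $b\in J_jP$ for each $j\in F\setminus S$. Indeed, by dimension every facet of $\Gamma^{\{j\}}$ meets all the other $V_i$, so $I^S$ contains a nonzerodivisor modulo $J_j$. It follows that $a\otimes a$ maps $X(M)$ into $\Omega\otimes K\otimes K$. This map commutes with $\partial$.

Suppose that $Y\lambda\otimes\lambda$ is homologous to $w$ of degree $0$. Apply $a\otimes a$ and project to internal $x$-degree $2p+2s$. The square goes to $Yg^2$, in homological degree $0$, while $w$ goes to a $\partial$-cycle in homological degree $2p$. The complex $\Omega\otimes K\otimes K$ is bounded and is exact in homological degrees above $\nu$. By Lemma~\ref{tate}(i), the image of $w$ is a $\partial$-boundary. Thus $Yg^2=\partial r$ for some $r$.

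Now use minus the homological degree as weight. The complex $\overline{\Omega\otimes K\otimes K}$ is the Koszul complex on $\Omega$ of the sequence $\mathbf f^{[2]}$ of squares, so it is exact in negative weights. By Lemma~\ref{tate}(ii) we may assume that $r$ has weights $\ge-2$, and then
\[
Yg^2=\bar{\mathsf d}[r_{-2}]\in\mathbf f^{[2]}\Omega .
\]
Let $\phi:P\to P$ be the additive map that sends $\kappa^2Yx^{2\alpha}y^{2\beta}$ to $\kappa x^\alpha y^\beta$ for $\kappa\in\kk$ and kills all other monomials. It satisfies $\phi(b^2b')=b\,\phi(b')$ and $\phi(\Omega)\subseteq\Omega$. Hence $g=\phi(Yg^2)\in\mathbf f\Omega$, a contradiction.
\end{proof}

We next build a complex mapping to $X(M)$ in which the degree of a cycle can be lowered to $0$. Adjoin to $\widetilde R$ square-zero variables $z_{vj}$ of multidegree $v$, for $j\in F$ and $v\in V_j$, again killing every multidegree whose support is not in $\Gamma$. They have degree $0$ and weight $-1$, and they count as variables in the excess. Let $\delta$ be the derivation $z_{vj}\mapsto x_{vj}+x_v$. Define $\widetilde X(M)$ like $X(M)$, using the ideals generated by the $\widetilde I^{S\cap S'}$ in this ring. Sending $x_{vj}\mapsto x_v$ and $z_{vj}\mapsto0$ gives a map $\pi:\widetilde X(M)\to X(M)$ that commutes with all the operators.

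The graded dual $U^*$ is a union of nilpotent $U$-modules containing $\kk$.

\begin{proposition}\label{lower}
If $M\otimes M$ is nilpotent, then $\widetilde X(M\otimes U^*)$ has no $\mathsf d$-cohomology in positive degrees.
\end{proposition}

\begin{proof}
Let $L=C(W,E,r)$. By Lemma~\ref{koszul}, the complex $C\otimes U^*$ is the Koszul resolution of $\kk$, and $L\otimes U^*$ computes $\operatorname{Tor}^C(L,\kk)$. As $L$ has a linear resolution, $L\otimes U^*$ is exact at $L_i\otimes U^*$ for $i>0$. By extensions and direct limits, the same holds for $L\otimes N\otimes U^*$ whenever $N$ is a union of nilpotent modules. Hence it holds for $L\otimes\widehat M\otimes\widehat M$, where $\widehat M=M\otimes U^*$.

Put $f_j=e'_j+e''_j$. In the basis $f_Be''_S$ of monomials in the $e'_j,e''_j$, the coefficient ideal of $f_Be''_S$ is generated by $\widetilde I^{B\cap S}$. Also
\[
\mathsf d=\delta+\sum_j\theta'_jf_j+\sum_j(\theta'_j+\theta''_j)e''_j+\sum_i(\eta'_i+\eta''_i)y_i .
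\]
Filter successively by the number $h$ of $z$-factors, by $|B|$, and by the size of $S_0=S\cap(F\setminus B)$. These filtrations are finite. Fixing the $z$-monomial, $B$ and $S_0$ gives a summand
\[
C(W,F\setminus B,r)\otimes\widehat M\otimes\widehat M,\qquad r=d+1+h-|B|-|S_0|,
\]
where $W$ is the vertex set of the closed star of the support of the $z$-monomial. Here $r\ge0$, since $B$ and $S_0$ are disjoint subsets of $\{0,\dots,d\}$. So the first paragraph applies.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

It remains to lift squares along $\pi$. This is the only place where the hypotheses (a) and (b) are used. The case $2k=d$ of (b) follows from (a) with $F=\emptyset$, so in (b) we assume that $d\ge7$ when $k=3$.

Let $M$ be as in Proposition~\ref{generic}, with a basis that is homogeneous for parity. Let $\theta_j^{(2)}$ be the matrix obtained by squaring the entries of $\theta_j$.

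Put $\PP=\kk[x_v:v\in V]$. For $j\in F$, let $\PP_j$ be obtained from $\PP$ by adjoining the $x_{vj}$ and $z_{vj}$, with differential $\delta$, and let $\JJ_j$ be its ideal generated by the $x_{vj}$. These are complexes of free $\PP$-modules, with the number of $z$-factors as homological degree. The map $\PP_j\to\PP$ is a homotopy equivalence, and $\PP_j/\JJ_j$ is the Koszul complex on $(x_v)_{v\in V_j}$. Hence
\begin{equation}\label{resJ}
\JJ_j\simeq\bigoplus_{\emptyset\ne G\subseteq V_j}\PP(-G),
\end{equation}
the truncated Koszul complex with $G$ in homological degree $|G|-1$.

For $T\subseteq F$, let $I_T^S$ be the analogue of $I^S$ in the polynomial ring $\PP^T=\PP/(x_v:v\in V_T)$. Write $\PP_j^S$ for $\JJ_j$ if $j\in S$, and for $\PP_j$ otherwise. For $E\subseteq F\setminus T$ put
\[
N(T,E)=\bigoplus_{S\subseteq[d]\setminus T}\Bigl(I_T^{S\cap E}\otimes_\PP\bigotimes_{j\in F\setminus(T\cup E)}\PP_j^S\Bigr)e_S\otimes M .
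\]
For $j\in T\cup E$ the variable $x_{vj}$ acts as $x_v$. Here multidegrees refer to the factor in parentheses only. Multidegree $\alpha$ in homological degree $h$ has weight $|\alpha|-2h$. The exact operation $\flat$ keeps the even multidegrees with support in $\Gamma$. Applied to $N(T,E)$, or to a shift $N(T,E)(-\beta)$, it gives a complex with differential $\delta+\sum_j\theta_j^{(2)}e_j$, of weight $2$. In a mapping cone, the weights of the source are lowered by $2$.

\begin{lemma}\label{compare}
Under (a) or (b), the cone of $N(\emptyset,\emptyset)^\flat\to N(\emptyset,F)^\flat$ is exact in weights $\ge2(d-k+1)$.
\end{lemma}

\begin{proof}
(a) Fix $S$ and an even multidegree $\alpha$. By \eqref{resJ}, the source is equivalent to a complex whose basis consists of the families $(G_j)_{j\in S\cap F}$ with $\emptyset\ne G_j\subseteq V_j$ and $\sum_j G_j\le\alpha$. Each vertex lies in at most two of the $V_j$, so the last condition only says that each $G_j$ lies in the support of $\alpha$. The complex is thus a tensor product of chain complexes of simplices, and it resolves $(I_\emptyset^S)_\alpha$. Filtering by $S$ shows that the cone is exact.

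(b) Now $F=[d]$. Say that a complex is \emph{built from} others if it arises from them by finitely many extensions and quasi-isomorphisms.

Fix $T$ and consider the cube $E\mapsto N(T,E)$. The cone of $N(T,\emptyset)\to N(T,F\setminus T)$ is built from the total cones of the subcubes $\{E\subseteq T_1\}$, for $\emptyset\ne T_1\subseteq F\setminus T$. To see this, factor the map along edges of the cube, and note that the total cone of an upper facet of any subcube is an extension of the total cones of the opposite facet and of the whole subcube.

In the total cone for $T_1$, a term with $j\in T_1\setminus S$ is acyclic, because $\PP_j\to\PP$ is a homotopy equivalence. So only the subcomplex with $S\supseteq T_1$ matters. It is the tensor product of the flat factors for $j\notin T\cup T_1$ with
\[
\TT=\text{the total cone of }\Bigl(I_T^E\otimes\bigotimes_{j\in T_1\setminus E}\JJ_j\Bigr)_{E\subseteq T_1}.
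\]
The complex $\TT$ is extended from the polynomial ring on $V_{T_1}\setminus V_T$. Over that ring its homology has finite length, since inverting a variable in $V_j$ makes the maps in direction $j$ quasi-isomorphisms. The ideal $I_T^E$ has regularity at most $|E|$ by \cite{ds}. By \eqref{resJ} and the regularity bound, $H_h(\TT)$ is therefore filtered by modules $\PP^{T\cup T_1}(-\beta)$ with $\beta$ supported on $V_{T_1}$ and $|\beta|\le|T_1|+h$.

So the cone is built from complexes $N(T\cup T_1,\emptyset)(-\beta)$, with weights shifted by $\omega_1=|\beta|-2h$. We claim that
\begin{equation}\label{shift}
\omega_1\le\min\{|T_1|,\,2|T_1|-3\}.
\end{equation}
We know that $\omega_1\le|T_1|-h$, which leaves two cases. If $T_1=\{j\}$, then $H_0(\TT)=0$, and $H_h(\TT)$ for $h\ge1$ is the Koszul homology of $(x_v)_{v\in V_j}$ on $\PP^T$; hence $|\beta|=h$. If $T_1=\{i,j\}$ and $h=0$, the homology is $(J_i\cap J_j)/J_iJ_j$, formed in $\PP^T$; hence $|\beta|=1$. This proves \eqref{shift}.

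Each $N(T,\emptyset)$ is an extension of $N(T,F\setminus T)$ and of the cone just studied, with weights raised by $2$. Iterating, the cone in the lemma is built from complexes $\bigl(N(T,F\setminus T)(-\beta)\bigr)^\flat$. Here $T=T_1\sqcup\dots\sqcup T_s$ with $s\ge1$, the multidegree $\beta$ is supported on $V_T$, and the weights are shifted by
\[
\omega=\sum_{i=1}^s\omega_i+2(s-1)\le\min\{|T|+2s-2,\ 2|T|-s-2\}.
\]
Such a complex is zero unless $\beta$ is even and its support is a face $G$. In that case squaring identifies it with $L(T,\Gamma^T\cap\lk G)$, doubling the degrees.

If $T\ne F$, then by Lemma~\ref{euler}(ii) its cohomology has weight at most $\omega+2(d-|T|-1)\le2d-5$. If $T=F$, it lies in weight $\omega\le2d-3$, which suffices for $k\le2$. For $k=3$ we need $\omega\le2d-5$. This holds if $s\ge3$, and otherwise $\omega\le d+2\le2d-5$ because $d\ge7$.
\end{proof}

\begin{lemma}\label{lift}
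Let $\lambda\in Q_k(M)$ be a cycle of degree $p>d-k$ that is homogeneous for parity. Then $Y\lambda\otimes\lambda$ is $\partial$-homologous to the image under $\pi$ of a $\partial$-cycle of $\widetilde X(M)$.
\end{lemma}

\begin{proof}
Let $Z$ be the part of parity $0$ in the cone of $\pi$, with $\delta+\pi$ in the role of $\delta$. It contains $Y\lambda\otimes\lambda$, and we must show that this element is a $\partial$-boundary in $Z$.

The involution permutes the monomial basis of $Z$, so $\overline Z$ is spanned by the fixed basis elements. These have $S=S'$ and two equal factors from $M$, so the multidegree of their variables is even. On them $D'D''$ acts by the squares of the entries of $D$. Filter $\overline Z$ by the number of letters $y_i$, $e'_0$, $e''_0$; this filtration is finite in each weight. The factors are sums of direct summands of the cone in Lemma~\ref{compare}. So $\overline Z$ is exact in weights $\ge2p$. By Lemma~\ref{tate}(ii), our cycle is homologous to cycles of arbitrarily high weight. As the excess is fixed, it can thus be moved into the subcomplex $Z_{\ge n}$ of $y$-degree at least $n$, for any $n$.

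By Lemma~\ref{tate}(i), it now suffices to show that $Z_{\ge n}$ is $\mathsf d$-acyclic for large $n$. Filtering by $y$-degree removes the terms $\eta_iy_i$. So we must show that the analogues of $X(M)$ and $\widetilde X(M)$ without letters $y_i$, summed over all excesses, have cohomology of finite length over $\widetilde R$.

This cohomology is killed by each $x_{vj}+x_v$, since multiplication by $z_{vj}$ is a homotopy. It is therefore supported on $\operatorname{Spec}R$. Localize at a closed point there with support $G\ne\emptyset$, and filter by the number of $z$-factors and of letters other than the $e'_j$ with $j\in A(G)$. The factors are tensor products of the complex in $(*)$ with modules, so they are acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $H^p(Q_k(M))\ne0$ for some $p$ with $d-k<p\le d$. Choose a cycle $\lambda$, homogeneous for parity, that represents a nonzero class. By Lemma~\ref{lift}, $Y\lambda\otimes\lambda$ is homologous to $\pi(w)$ for a $\partial$-cycle $w$. By Proposition~\ref{lower} and Lemma~\ref{tate}(i), $w$ is homologous in $\widetilde X(M\otimes U^*)$ to an element of degree $0$. This already happens in $\widetilde X(M\otimes N)$ for some nilpotent $N$ with $\kk\subseteq N\subseteq U^*$.

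So $Y\lambda\otimes\lambda$ is homologous in $X(M\otimes N)$ to an element of degree $0$. But $\lambda$ is nonzero in $H^p(Q_k(M\otimes N))$ by Proposition~\ref{generic}, and this contradicts Proposition~\ref{detect}. Lemma~\ref{euler}(i) now gives
\[
\xi_k(\Delta,F)=\frac{\dim H^{d-k}(Q_k(M))}{\dim M}\ge0.\qedhere
\]
\end{proof}

\section{Concluding remarks}\label{sec:end}

The \emph{theta polynomial} of a homology ball $B$ is $\theta(B,t)=h(B,t)-h(\partial B,t)$; see \cite{ath2}. Suppose that $B$ is flag and $\partial B$ is induced. Then $\Delta=B\cup(u*\partial B)$ is a flag sphere, and $\theta(B,t)$ has the $\gamma$-coefficients $\xi_k(\Delta,\{u\})\ge0$. The case $|F|=2$ of Theorem~\ref{main} makes these coefficients monotone too.

\begin{corollary}
If $B'$ is a flag subdivision of such a ball $B$, then $\theta(B',t)-\theta(B,t)$ is $\gamma$-positive.
\end{corollary}

\begin{proof}
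Run the proof of Theorem~\ref{mono} on $\Delta'=B'\cup(u*\partial B')$, for the vertices $v\ne u$. Apply \eqref{step} to the sphere and to the link of $u$. In the step at $v$, the number $\xi_k(\,\cdot\,,\{u\})$ drops by $\xi_k(\Delta^+,\{u,v^+\})$ if $v\in\partial B$, and by $\xi_k(\Delta^+,\{v^+\})$ otherwise. Both are nonnegative.
\end{proof}

Juhnke-Kubitzke, Murai and Sieg \cite[Theorem~4.4]{kms} proved that a triangulation of the simplex on $[n]$ satisfies
\[
\ell(\Gamma,t)=\sum_{S\subseteq[n]}\theta(\Gamma_S,t)\,d_{n-|S|}(t),\qquad\theta(\Gamma_\emptyset,t)=1.
\]
With Theorems~\ref{classical} and~\ref{main}, this shows that the permutations counted by Lin and Zeng give a sharp lower bound.

\begin{corollary}
Let $\Gamma$ be a flag triangulation of the simplex on $[n]$, $n\ge2$, such that $\partial\Gamma_S$ is induced in $\Gamma_S$ for all nonempty $S$. Then $\xi_k(\Gamma)\ge|\widetilde\D_{n,k}|$ for all $k$, with equality for the barycentric subdivision.
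\end{corollary}

For an arbitrary flag subdivision of the simplex, the inequality $\xi_k\ge0$ remains open when $4\le k<d/2$. Every step of our proof except Lemma~\ref{compare} holds for all $F$ and $k$. The conjecture would therefore follow if Lemma~\ref{lift} could be proved without the hypotheses (a) and (b). Our method also needs homology over $\mathbb F_2$, and says nothing about complexes that are homology spheres only in other characteristics.

\end{document}
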